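\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathrsfs}
\usepackage{enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ap}{\mathbb{A}^{p}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\kbar}{\bar k}
\newcommand{\conn}{^\circ}
\newcommand{\inv}{^{-1}}
\newcommand{\geo}{^{\mathrm{geo}}}
\newcommand{\nr}{^{\mathrm{nr}}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\PiFr}{\Pi_{\mathrm{Fr}}}
\newcommand{\hPi}{\widehat{\Pi}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\hE}{\widehat{\mathscr{E}}}
\newcommand{\sU}{\mathscr{U}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Int}{Int}
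\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{Monodromy groups over the field of coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose $X$ is a smooth variety over a finite field of characteristic $p$,
$E$ is a number field, and $(\rho_\lambda)$ is a semisimple $E$-compatible
system of representations of $\pi_1(X)$.
Each place $\lambda$ prime to $p$ gives an algebraic monodromy group over
$E_\lambda$, which is in general disconnected.
We show that these groups all come from one group defined over $E$ itself.
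This answers a question of Chin; the case of identity components is due to Hui.
More generally, the $\ell$-adic pro-semisimple completions of $\pi_1(X)$,
for $\ell\neq p$, have a common form over $\Q$ that respects Frobenius classes.

The tautological representations behave differently.
Their restrictions to the identity components have a common $E$-form when $E$
is totally imaginary, but we construct a pure system with $E=\Q$ and connected
monodromy for which they do not.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $X$ be a smooth connected variety of positive dimension over a finite field
of characteristic $p$.
Let $\Pi$ be its \'etale fundamental group, $\Pi\geo$ its geometric fundamental
group, and $\PiFr\subset\Pi$ the dense set of positive powers of Frobenius
elements at closed points.
Let $E\subset\Qbar\subset\C$ be a number field.
Throughout, $\ell$ is a prime other than $p$, and $\lambda$ is a finite place of
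$E$ not above $p$.
Reductive and semisimple groups over fields are allowed to be disconnected.

Suppose that $(\rho_\lambda)$ is an \emph{$E$-compatible system}.
By this we mean that each
$\rho_\lambda\colon\Pi\longrightarrow\GL_n(E_\lambda)$
is a continuous semisimple representation, and that for $F\in\PiFr$ the
characteristic polynomial of $\rho_\lambda(F)$ has coefficients in $E$ and does
not depend on $\lambda$.
Let $G_\lambda$ and $G_\lambda\geo$ be the Zariski closures of
$\rho_\lambda(\Pi)$ and $\rho_\lambda(\Pi\geo)$.

For pure systems on curves, Chin \cite[Conjecture 1.1]{chin} conjectured that,
after a finite extension of $E$, the groups $G_\lambda$ and their tautological
representations come from a single group and a single representation.
He then asked whether the group can be defined over $E$ itself, observing that
the philosophy of motives does not predict this.
For the identity components $G_\lambda\conn$, the conjecture is proved in
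\cite{chin}, and the question is answered by Hui \cite[Theorem 1.1]{hui}.
We go further in three ways.
\begin{enumerate}[(A)]
\item
We prove the conjecture, and answer the question affirmatively, for the full
groups $G_\lambda$.
No purity or irreducibility is assumed.
\item
We treat all compatible systems on $X$ at once.
That is, we construct one group scheme over $\Q$ from which all of the groups
in (A) are obtained.
\item
Hui constructs a common $E$-form of the inclusions
$G_\lambda\conn\subset\GL_n$ when they are absolutely irreducible, and expects
a common form to exist in general \cite[footnote in \S1.2.1]{hui}.
We show that one exists if $E$ is totally imaginary, and that it need not exist
if $E=\Q$.
\end{enumerate}

To state the results, we need some notation.
For a reductive or pro-reductive group $G$ over a field $k$, let
$[G]=\Spec k[G]^{G\conn}$ be the quotient of $G$ by the conjugation action of
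$G\conn$, and write $g\mapsto[g]$ for the quotient map.
Let $\Ap$ be the ring of finite adeles of $\Q$ away from $p$.

\begin{thm}
\label{thm:common-form}
Let $(\rho_\lambda)$ be an $E$-compatible system.
There exist a reductive $E$-group $G$ and, for every $\lambda$, an
$E_\lambda$-isomorphism
$\varphi_\lambda\colon G_\lambda\longrightarrow G_{E_\lambda}$.
They can be chosen so that the maps $r_\lambda=\varphi_\lambda\circ\rho_\lambda$
have the following properties.
\begin{enumerate}[\upshape(a)]
\item
For $F\in\PiFr$, the point $[r_\lambda(F)]$ lies in $[G](E)$ and does not depend
on $\lambda$.
\item
The $r_\lambda$ are the components of a continuous homomorphism
$\Pi\longrightarrow G(E\otimes\Ap)$.
\item
There is an $E$-subgroup $G\geo\subseteq G$ such that
$\varphi_\lambda(G_\lambda\geo)=G\geo_{E_\lambda}$ for all $\lambda$.
\item
There is a representation $R$ of $G$, defined over a finite extension $E'$ of
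$E$, such that $R\circ r_\lambda\cong\rho_\lambda$ over $E'_{\lambda'}$ for all
$\lambda$ and all $\lambda'\mid\lambda$.
\end{enumerate}
\end{thm}

Following Drinfeld \cite{drinfeld}, let $\hPi_\ell$ be the
\emph{$\ell$-adic pro-semisimple completion} of $\Pi$.
This is the inverse limit of the semisimple $\Q_\ell$-groups $G$ equipped with a
continuous homomorphism $\Pi\longrightarrow G(\Q_\ell)$ with Zariski-dense image.
Drinfeld proves that $\hPi_\ell$ is independent of $\ell$ after passing to
algebraic closures, with isomorphisms taken modulo conjugation by the identity
component.
Since conjugation has been divided out, the Galois action that he obtains is not
a descent datum.
He expects an actual gerbe over $\Q$ to lie behind it
\cite[Remarks 1.4.3 and 1.4.4]{drinfeld}.
We deduce Theorem \ref{thm:common-form} from the following result.

\begin{thm}
\label{thm:completion}
There exist a pro-semisimple $\Q$-group $P$ and, for every $\ell$, a
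$\Q_\ell$-isomorphism $\hPi_\ell\longrightarrow P_{\Q_\ell}$, such that the
resulting maps $r_\ell\colon\Pi\longrightarrow P(\Q_\ell)$ have the following
properties.
\begin{enumerate}[\upshape(a)]
\item
For $F\in\PiFr$, the point $[r_\ell(F)]$ lies in $[P](\Q)$ and does not depend on
$\ell$.
\item
The $r_\ell$ are the components of a continuous homomorphism
$\Pi\longrightarrow P(\Ap)$.
\end{enumerate}
Moreover, $P(\R)$ is compact and meets every connected component of $P$.
\end{thm}

Here the groups of points carry the inverse limit topology.
The representations of $P$ thus form a Tannakian category over $\Q$ that
becomes, over each $\Q_\ell$, the category of lisse sheaves on $X$ with
semisimple monodromy group.
We do not claim that $P$ is canonical; see \S\ref{sec:remarks}.

Statement (C) is the following.
By a \emph{common $E$-form} of the inclusions $G_\lambda\conn\subset\GL_n$, we
mean an $E$-subgroup of $\GL_n$ that is $\GL_n(E_\lambda)$-conjugate to
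$G_\lambda\conn$ for every $\lambda$.

\begin{thm}
\label{thm:representations}
\begin{enumerate}[\upshape(a)]
\item
If $E$ is totally imaginary, then for every $E$-compatible system, the inclusions
$G_\lambda\conn\subset\GL_n$ have a common $E$-form.
\item
If $p\equiv1\pmod 5$, then on some curve in characteristic $p$ there is a
$\Q$-compatible system of rank $16$, pure of weight $0$ and with connected
monodromy groups, for which these inclusions have no common $\Q$-form.
\end{enumerate}
\end{thm}

The three theorems are proved in \S\ref{sec:proofs}.

One step of our proof, Lemma \ref{lem:existence}, uses a pinning as in Adler and Lansky \cite{adler-lansky}.
Given commuting actions of a Galois group and a finite group $\Gamma$ on a root
datum, they lift both actions to a quasisplit group by means of a pinning, and
then realize the remaining discrepancy by a twist.
In our situation, $\Gamma$ is the component group of a monodromy group, and the
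Galois action comes from the rationality of Frobenius traces.
What is new is that we must descend an extension of $\Gamma$ that need not split.
The pinned lift of the Galois action then fails to be an action, by a
$2$-cocycle with values in $Z/Z^\Gamma$, where $Z$ is the center of the identity
component.
We cancel this cocycle with an inner twist.
The obstruction to doing so lies in $H^3(\Q,Z^\Gamma)$, so it is detected at the
real place, and there it vanishes by purity.

We rely heavily on earlier work.
The independence of the component groups is due to Serre, and the study of
geometric monodromy groups in compatible systems to Larsen and Pink
\cite{larsen-pink}; see \cite[\S1]{chin}.
The comparison over algebraically closed fields is Drinfeld's, as is the use of
pinnings to describe the disconnected groups that occur
\cite[\S2.2]{drinfeld}.
From \cite{hui} we borrow the plan of controlling almost all places by a theorem
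of B\"ockle, Gajda, and Petersen \cite{bgp}, and letting the places above $p$
absorb the global obstruction.
For connected groups, Theorem \ref{thm:common-form}(b) is
\cite[Corollary 1.2]{hui}, and Theorem \ref{thm:common-form}(a) is proved under
further hypotheses in \cite[Corollary 1.4]{hui}.
Lemma \ref{lem:existence} is close in spirit to Borovoi's Hasse principle for
nonabelian $H^2$ \cite{borovoi:h2}.
Gaitsgory, Lin, and Reeves \cite{glr} have recently used Drinfeld's theorem to put
a rational structure on the excursion algebra, and they meet a continuity question
like the one in Lemma \ref{lem:marking}.
Their algebra consists of conjugation invariants, so the descent of the group
itself does not arise.

\section{Forms of disconnected semisimple groups}
\label{sec:forms}

Let $G$ be a semisimple $\Qbar$-group such that $G\conn$ is simply connected.
Let $\Gamma=G/G\conn$, let $Z$ be the center of $G\conn$, and put
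\[
H=G\conn/Z^\Gamma,\qquad A=Z/Z^\Gamma .
\]
Then $H$ acts faithfully on $G$ by conjugation, and $A$ is the center of $H$.
For each place $v$ of $\Q$, fix an embedding of $\Qbar$ in $\Qbar_v$, taking the
given one when $\Qbar_v=\C$.
Let $k$ denote either a number field in $\Qbar$ or one of the fields $\Q_v$.
Its algebraic closure $\kbar$ thus contains $\Qbar$.
Write $\Gal(k)=\Gal(\kbar/k)$.

\begin{lem}[Drinfeld {\cite[\S2]{drinfeld}}]
\label{lem:rigidity}
An automorphism of $G_{\kbar}$ that induces the identity on $[G]_{\kbar}$ belongs
to $H(\kbar)$.
\end{lem}

By Galois descent, a $k$-form of $G$ is the same as an action $s$ of $\Gal(k)$ on
the group $G_{\kbar}$, with $s(\sigma)$ semilinear with respect to $\sigma$, for
which each regular function has an open stabilizer.
Any two $k$-forms agree on an open subgroup of $\Gal(k)$.
An \emph{equivalence} between two $k$-forms is an element of $H(\kbar)$
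conjugating one to the other.
It is a $k$-isomorphism between the corresponding $k$-groups, and it induces the
identity on $[G]_{\kbar}$.

\begin{defn}
\label{defn:marking}
Let $C$ be a Zariski-dense subset of $[G](\Qbar)$.
A $k$-form of $G$ is \emph{admissible} if it makes every point of $C$ rational.
We call $C$ a \emph{marking} if
\begin{enumerate}[(M1)]
\item
for each $\sigma\in\Gal(\Q)$, some $\sigma$-semilinear automorphism of $G$ fixes
$C$ pointwise; and
\item
$G$ has an admissible form over some number field.
\end{enumerate}
\end{defn}

For the rest of this section, fix a marking $C$.
Since $C$ maps onto $\Gamma$, a semilinear automorphism that fixes $C$ pointwise
acts trivially on $\Gamma$.

\begin{rem}
\label{rem:h1}
Let $s$ be an admissible $k$-form, and $H_s$ the form of $H$ that it induces.
If $s'$ is another admissible $k$-form, then
$\sigma\mapsto s'(\sigma)s(\sigma)\inv$ is a continuous cocycle in $H_s(\kbar)$,
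by Lemma \ref{lem:rigidity}.
Conversely, twisting $s$ by such a cocycle gives an admissible form.
Hence the equivalence classes of admissible $k$-forms correspond to the elements
of $H^1(k,H_s)$.
\end{rem}

\begin{lem}
\label{lem:existence}
If $G$ has an admissible $\R$-form, then it has an admissible $\Q$-form.
\end{lem}

\begin{proof}
Choose a pinning of $G\conn$.
Let $\sE$ be the group of semilinear automorphisms of $G$ that fix $C$ pointwise
and preserve the pinning.
The group $H(\Qbar)$ acts transitively on pinnings, with stabilizer $A$.
So (M1) and Lemma \ref{lem:rigidity} give an exact sequence
\[
1\longrightarrow A\longrightarrow\sE\longrightarrow\Gal(\Q)\longrightarrow1 .
\]
By (M2), there is an admissible form $s_K$ over a number field $K$.
Enlarging $K$, we may assume that it is Galois over $\Q$ and that $s_K$ takes its
values in $\sE$.
If $e\in\sE$ lies above $\sigma$, then
$\tau\mapsto e\,s_K(\sigma\inv\tau\sigma)\,e\inv$ is another $K$-form, so it agrees
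with $s_K$ on an open subgroup.
Therefore $\sE$ is a profinite group in which $s_K$ identifies $\Gal(K)$ with an
open subgroup.

Since $A$ acts trivially on $G\conn$, the action of $\sE$ defines a quasisplit
$\Q$-form $G^*$ of $G\conn$.
Since $\sE$ acts trivially on $\Gamma$, the actions of $\Gal(\Q)$ and $\Gamma$ on
the based root datum commute, and $G^*$ is the pinned group attached to this pair
of actions in \cite{adler-lansky}.
In particular, $Z^\Gamma$ is a $\Q$-subgroup of $G^*$.
Put $H^*=G^*/Z^\Gamma$.

Choose a continuous section $\sigma\mapsto e_\sigma$ of
$\sE\longrightarrow\Gal(\Q)$ extending $s_K$, and define a $2$-cocycle $a$ in $A$
by $e_\sigma e_\tau=a_{\sigma,\tau}e_{\sigma\tau}$.
For a continuous cochain $h\colon\Gal(k)\longrightarrow H^*(\kbar)$, write
$\partial h(\sigma,\tau)=h_\sigma\,\sigma(h_\tau)\,h_{\sigma\tau}\inv$, and
similarly for cochains in $G^*$.
We have
\[
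(h_\sigma e_\sigma)(h_\tau e_\tau)
=h_\sigma\,\sigma(h_\tau)\,a_{\sigma,\tau}\,e_{\sigma\tau}.
\]
Together with Lemma \ref{lem:rigidity}, this shows that the admissible $k$-forms
are exactly the maps $\sigma\mapsto h_\sigma e_\sigma$ with
\begin{equation}
\label{eq:neutral}
\partial h=a\inv .
\end{equation}

By hypothesis, \eqref{eq:neutral} has a solution $h$ over $\R$.
Lift it to a cochain $g$ in $G^*(\C)$.
Then $\partial g$ is a $2$-cocycle in $Z$ lifting $a\inv$.
Now consider the exact sequence
\[
H^2(\Q,Z)\longrightarrow H^2(\Q,A)\longrightarrow H^3(\Q,Z^\Gamma).
\]
We have just seen that the image of $a\inv$ in the last group dies in
$H^3(\R,Z^\Gamma)$.
But $H^3(\Q,M)\longrightarrow H^3(\R,M)$ is bijective for every finite Galois
module $M$ \cite[Theorem I.4.10(c)]{milne}.
So the class of $a\inv$ is the image of some $z\in H^2(\Q,Z)$.

The coboundary map $H^1(\Q,G^*_\ad)\longrightarrow H^2(\Q,Z)$ is surjective
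\cite[Theorem 6.20]{platonov-rapinchuk}.
Thus $z$ is the class of $\partial g'$ for some continuous cochain $g'$ in
$G^*(\Qbar)$.
If $h'$ is the image of $g'$ in $H^*(\Qbar)$, then $\partial h'$ is cohomologous
to $a\inv$.
Multiplying $h'$ by a suitable cochain in $A$, we obtain a solution of
\eqref{eq:neutral} over $\Q$.
\end{proof}

We next consider integral structures.
Let $G'$ be an admissible $\Q_\ell$-form of $G$.
By a \emph{model}, we mean a semisimple $\Z_\ell$-group scheme $\cG$ with connected
fibers whose generic fiber is $(G')\conn$.
Let $\St(\cG)$ be the group of all $g\in G'(\Q_\ell)$ such that $\Int(g)$ extends to
an automorphism of $\cG$.
Call the pair $(G',\cG)$ \emph{unramified} if $\St(\cG)$ maps onto $\Gamma$.

\begin{lem}
\label{lem:unramified}
Suppose that $\ell$ does not divide $|Z|$.
Given two unramified pairs, there is an equivalence between the two forms that
carries one model to the other.
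\end{lem}

\begin{proof}
Let $s,s'$ be the two Galois actions, and $\cG,\cG'$ the two models.
Let $\cO$ be the ring of integers of the maximal unramified extension $\Q_\ell\nr$,
and let $I=\Gal(\Qbar_\ell/\Q_\ell\nr)$.
Both models split over $\cO$, so each has a pinning over $\cO$.
After conjugating the second pair by an element of $H(\Qbar_\ell)$, we may assume
that these give the same pinning of $G\conn$ over $\Qbar_\ell$.
Let $\widetilde\Gamma$ be the stabilizer of this pinning in $G(\Qbar_\ell)$.
It is an extension of $\Gamma$ by $Z$.

We claim that $s(I)$ fixes $\widetilde\Gamma$ pointwise.
It fixes $Z$, since the center of $\cG$ is \'etale.
Given $\gamma\in\Gamma$, choose $g\in\St(\cG)$ above $\gamma$.
Then $\Int(g)$ carries our pinning to another pinning of $\cG$ over $\cO$.
The two differ by an element of $\cG_\ad(\cO)$, and this lifts to some
$y\in\cG(\cO)$ because $\cG\longrightarrow\cG_\ad$ is finite \'etale.
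Now $y\inv g$ is an $s(I)$-fixed element of $\widetilde\Gamma$ above $\gamma$.
This proves the claim, and the same argument applies to $s'$.

For $\sigma\in I$, the element $s'(\sigma)s(\sigma)\inv$ of $H(\Qbar_\ell)$ preserves
the pinning, so it acts trivially on $G\conn$.
By the claim, it also acts trivially on $\widetilde\Gamma$.
Hence $s=s'$ on $I$.
The two forms therefore coincide over $\Q_\ell\nr$, and $\cG_\cO=\cG'_\cO$ by the
isomorphism theorem for pinned groups.

It follows that the cocycle $s's\inv$ factors through $\Gal(\Q_\ell\nr/\Q_\ell)$, and
that its values lie in $H_s(\Q_\ell\nr)$ and preserve $\cG_\cO$.
Let $\cH=\cG/Z^\Gamma$.
Since $\cH\longrightarrow\cG_\ad$ is finite, these values lie in $\cH(\cO)$.
Every $\cH$-torsor over $\Z_\ell$ is trivial, by Lang's theorem and Hensel's lemma.
So the cocycle is the coboundary of an element of $\cH(\cO)$, and this element is
the required equivalence.
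\end{proof}

\begin{rem}
\label{rem:global-unramified}
Let $G'$ be an admissible $\Q$-form.
For some $m$, it extends to a smooth affine group scheme over $\Z[1/m]$ that is an
extension of the constant group $\Gamma$ by a semisimple group scheme $\cG'$.
For $\ell\nmid m$, each component is a $\cG'$-torsor and so has a $\Z_\ell$-point.
Thus $(G'_{\Q_\ell},\cG'_{\Z_\ell})$ is unramified.
Moreover $\St(\cG'_{\Z_\ell})=G'(\Z_\ell)$.
Indeed, the second group is contained in the first and maps onto $\Gamma$, and both
meet the identity component in $\cG'(\Z_\ell)$.
\end{rem}

\begin{rem}
\label{rem:kottwitz}
We will use the following results of Kottwitz
\cite[Theorem 1.2 and Proposition 2.6]{kottwitz}; see also
\cite[\S5]{borovoi:memoir}.
Let $M$ be a connected semisimple $\Q$-group, with (finite) algebraic fundamental
group $\pi_1(M)$.
There are maps
\[
\kappa_v\colon H^1(\Q_v,M)\longrightarrow\pi_1(M)_{\Gal(\Q_v)} .
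\]
For finite $v$, the map $\kappa_v$ is bijective.
The image of $\kappa_\infty$ is the kernel of the norm map
$\pi_1(M)_{\Gal(\R)}\longrightarrow\pi_1(M)$.
A family of local classes $\xi_v$, almost all trivial, comes from $H^1(\Q,M)$ if and
only if the images of the $\kappa_v(\xi_v)$ in $\pi_1(M)_{\Gal(\Q)}$ have sum zero.
\end{rem}

\begin{prop}
\label{prop:local-global}
Suppose given an admissible $\Q_v$-form $G_v$ for every place $v\neq p$, including
$v=\infty$.
Suppose also given, for almost all $\ell$, a model $\cG_\ell$ such that
$(G_\ell,\cG_\ell)$ is unramified.
Then there exist an admissible $\Q$-form $G'$ and equivalences
$\varphi_v\colon G_v\longrightarrow G'_{\Q_v}$ for all $v\neq p$, such that
$\varphi_\ell(\St(\cG_\ell))=G'(\Z_\ell)$ for almost all $\ell$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:existence}, there is an admissible $\Q$-form $s$.
For $v\neq p$, let $\xi_v\in H^1(\Q_v,H_s)$ be the class of $G_v$, as in Remark
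\ref{rem:h1}.
Almost all $\xi_v$ are trivial, by Lemma \ref{lem:unramified} and Remark
\ref{rem:global-unramified}.
The composite
\[
H^1(\Q_p,H_s)\stackrel{\kappa_p}{\longrightarrow}\pi_1(H_s)_{\Gal(\Q_p)}
\longrightarrow\pi_1(H_s)_{\Gal(\Q)}
\]
is surjective.
So by Remark \ref{rem:kottwitz}, we can choose $\xi_p$ in such a way that $(\xi_v)$
comes from a class in $H^1(\Q,H_s)$.
Twisting $s$ by this class gives an admissible $\Q$-form $G'$ that is equivalent to
$G_v$ over $\Q_v$ for all $v\neq p$.
For almost all $\ell$, take $\varphi_\ell$ to be the equivalence obtained by applying
Lemma \ref{lem:unramified} and Remark \ref{rem:global-unramified} to $G'$.
\end{proof}

\section{Pro-semisimple completions and their algebraic quotients}
\label{sec:completions}

We recall the results of Drinfeld that we need.

\begin{thm}[{\cite[Theorem 1.4.1, \S1.4.2, and \S3]{drinfeld}}]
\label{thm:drinfeld}
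There exist a pro-semisimple $\Qbar$-group $\hPi$ with component group $\Pi$, and a
map $c\colon\PiFr\longrightarrow[\hPi](\Qbar)$ over $\Pi$ with Zariski-dense image,
such that the following hold.
\begin{enumerate}[\upshape(i)]
\item
The group $\hPi\conn$ is simply connected.
\item
For each $\ell$, there is an isomorphism
$\hPi_\ell\otimes\Qbar_\ell\longrightarrow\hPi\otimes\Qbar_\ell$
taking $[F]$ to $c(F)$ for all $F\in\PiFr$.
\item
For each $\sigma\in\Gal(\Q)$, some $\sigma$-semilinear automorphism of $\hPi$ fixes
every $c(F)$.
\end{enumerate}
\end{thm}

Fix isomorphisms as in (ii), and use them to regard $\hPi_\ell$ as a $\Q_\ell$-form of
$\hPi$.
Let $\hE$ be the group of all semilinear automorphisms as in (iii).

\begin{lem}
\label{lem:traces}
Let $U$ be an open subgroup of $\Pi$, and $R$ a representation of
$\hPi\times_\Pi U$.
Then the characteristic polynomials of $R$ at the points $c(F)$, for
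$F\in U\cap\PiFr$, have their coefficients in a single number field.
All of their complex roots have absolute value $1$.
\end{lem}

\begin{proof}
Let $X_U$ be the finite \'etale cover of $X$ with fundamental group $U$.
Then $U\cap\PiFr$ is the set of positive powers of Frobenius elements of $X_U$.
By (ii), $R$ gives a lisse $\Qbar_\ell$-sheaf on $X_U$ with semisimple monodromy
group, so its irreducible constituents have determinants of finite order.
Such sheaves are pure of weight $0$
(\cite[Proposition VII.7]{lafforgue}, \cite[\S1]{deligne:finitude}),
and their Frobenius traces generate a number field
\cite[Th\'eor\`eme 3.1]{deligne:finitude}.
\end{proof}

Call an algebraic quotient of $\hPi$ \emph{rational} if it has a faithful
representation $R$ whose trace at each $c(F)$ lies in $\Q$.

\begin{rem}
\label{rem:rational}
Let $G$ be a rational quotient, with $R$ as above.
A semilinear automorphism of $\hPi$, or of $\hPi\otimes\Qbar_\ell$, that fixes every
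$c(F)$ also fixes the character of $R$, by density.
Thus it carries $R$ to an isomorphic representation, and so preserves $\ker R$.
It follows that $\hE$ acts on $G$, and that $\hPi_\ell$ has a quotient $G_\ell$ that
is a $\Q_\ell$-form of $G$.
\end{rem}

\begin{lem}
\label{lem:product}
There is a family $(G_i)$ of rational quotients of $\hPi$ such that the map
$\hPi\conn\longrightarrow\prod_iG_i\conn$ is an isomorphism.
Consequently, each $G_i\conn$ is simply connected, and, with
$\Gamma_i=G_i/G_i\conn$,
\begin{equation}
\label{eq:product}
\hPi=\Bigl(\prod_iG_i\Bigr)\times_{\prod_i\Gamma_i}\Pi .
\end{equation}
\end{lem}

\begin{proof}
Let $R$ be any representation of $\hPi$.
By Lemma \ref{lem:traces}, its traces at the $c(F)$ lie in a number field $K$.
For each embedding $\tau\colon K\longrightarrow\Qbar$, choose $e_\tau\in\hE$ lying above
an extension of $\tau$, taking $e_\tau=1$ when $\tau$ is the inclusion.
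The transform of $R$ by $e_\tau$ has trace $\tau(\tr R(c(F)))$ at $c(F)$.
Summing over $\tau$, we see that
\begin{equation}
\label{eq:rationalize}
\hPi\Big/\bigcap_\tau e_\tau(\ker R)
\end{equation}
is a rational quotient.

By (i), $\hPi\conn$ is a product $\prod_{j\in J}S_j$ of simply connected almost simple
groups.
The group generated by $\hE$ and the inner automorphisms of $\hPi$ permutes $J$.
We claim that its orbits are finite.
Each $S_j$ embeds in some algebraic quotient of $\hPi$, hence in a rational one, by
\eqref{eq:rationalize}.
By Remark \ref{rem:rational}, every factor in the orbit of $S_j$ embeds in the same
quotient.
These factors commute with one another, so there are only finitely many of them.

For an orbit $i\subseteq J$, let $N_i=\prod_{j\notin i}S_j$.
This subgroup is normal in $\hPi$ and stable under $\hE$.
The identity component of $\hPi/N_i$ is the algebraic group $\prod_{j\in i}S_j$, so some
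representation $R$ of $\hPi/N_i$ is faithful on it.
Let $G_i$ be the quotient \eqref{eq:rationalize} for this $R$.
Its kernel lies between $N_i$ and $\ker R$, so $G_i\conn=\prod_{j\in i}S_j$.
This proves the first assertion.
The natural map in \eqref{eq:product} is then an isomorphism both on identity
components and on component groups.
\end{proof}

For the rest of this section, let $G$ be one of the groups $G_i$, let
$\Gamma=G/G\conn$, and let $C$ be the image of $c(\PiFr)$ in $[G](\Qbar)$.

\begin{lem}
\label{lem:marking}
The set $C$ is a marking of $G$.
Moreover, $G$ has an admissible $\R$-form $G_\infty$ such that $G_\infty(\R)$ is a maximal
compact subgroup of $G(\C)$.
\end{lem}

\begin{proof}
The set $C$ is dense, and (M1) follows from Remark \ref{rem:rational}.

For $\gamma\in\Gamma$, let $G^{(\gamma)}\subseteq G$ be the preimage of the cyclic group
generated by $\gamma$.
Let $f$ be a $G\conn$-invariant regular function on the component $\gamma$, extended by
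zero to $G^{(\gamma)}$.
For each $x$ in that component, $G^{(\gamma)}$ is generated by $G\conn$ and $x$, so the
$G^{(\gamma)}$-class of $x$ equals its $G\conn$-class.
Thus $f$ is a class function on $G^{(\gamma)}$, and so it is a linear combination of
characters of $G^{(\gamma)}$.
By Lemma \ref{lem:traces}, it follows that each regular function on $[G]$ maps $C$ into
some number field.
Now take any form of $G$ over a number field $K$, and apply this to a finite set of
generators of $K[G]^{G\conn}$.
We see that the form becomes admissible over a finite extension of $K$, which is (M2).

Let $\mathsf K$ be a maximal compact subgroup of $G(\C)$.
It meets every component, and it is the group of real points of an $\R$-form $G_\infty$.
Write a given point of $C$ as $[g]$, with $g\in G(\C)$.
By the above description of invariant functions, we may replace $g$ by its semisimple
part.
By Lemma \ref{lem:traces}, applied to a faithful representation, $g$ then generates a
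relatively compact subgroup.
So $g$ is conjugate to an element of $\mathsf K$ under $G(\C)=\mathsf K\,G\conn(\C)$,
and hence under $G\conn(\C)$.
Therefore $[g]$ is a real point for $G_\infty$.
\end{proof}

The form $G_\ell$ of Remark \ref{rem:rational} is admissible, by Theorem
\ref{thm:drinfeld}(ii).

\begin{lem}
\label{lem:almost-all}
For almost all $\ell$, there is a model $\cG_\ell$ such that the image of $\Pi$ in
$G_\ell(\Q_\ell)$ lies in $\St(\cG_\ell)$.
In particular, $(G_\ell,\cG_\ell)$ is unramified.
\end{lem}

\begin{proof}
We use the following result \cite[Theorem 1.1(c)]{bgp}.
Suppose given a compatible system whose geometric monodromy groups are connected, and a
stable lattice in each member.
Then at almost all places, the schematic closure of the geometric monodromy group in the
automorphism group of the lattice is a semisimple group scheme.

The character of $G$ on $\Lie G$ is fixed by every semilinear automorphism of $G$.
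By (M1), it therefore takes rational values on $C$.
Hence the representations of $\Pi$ on the spaces $\Lie G_\ell$ form a $\Q$-compatible
system.
Let $U$ be the kernel of $\Pi\longrightarrow\Gamma$.
The Zariski closure of the image of $U$ in $\GL(\Lie G_\ell)$ is the adjoint group of
$G_\ell\conn$.
The closure of the image of $U\cap\Pi\geo$ is a normal subgroup of it with commutative
quotient, and so is the same group.

Choose a $\Pi$-stable lattice in each $\Lie G_\ell$, and apply the quoted result on the
cover $X_U$.
For almost all $\ell$, we obtain a semisimple $\Z_\ell$-group scheme whose generic fiber is
the adjoint group of $G_\ell\conn$.
It is normalized by $\Pi$, since $\Pi$ preserves both the generic fiber and the lattice.
Let $\cG_\ell$ be the simply connected cover of its identity component.
\end{proof}

\section{Proofs of the Main Theorems}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:completion}]
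Let $(G_i)$ be as in Lemma \ref{lem:product}.
By Lemmas \ref{lem:marking} and \ref{lem:almost-all}, Proposition
\ref{prop:local-global} applies to each $G_i$ and its local forms $G_{i,v}$.
We obtain admissible $\Q$-forms $G_i'$, with constant component groups $\Gamma_i$, and
equivalences $\varphi_{i,v}$.
Put
\[
P=\Bigl(\prod_iG_i'\Bigr)\times_{\prod_i\Gamma_i}\Pi .
\]
By \eqref{eq:product}, this is a $\Q$-form of $\hPi$, and the same formula with
$G_{i,\ell}$ in place of $G_i'$ gives $\hPi_\ell$.
So the $\varphi_{i,\ell}$ combine to give a $\Q_\ell$-isomorphism
$\hPi_\ell\longrightarrow P_{\Q_\ell}$.

Over $\Qbar_\ell$, this isomorphism is conjugation by an element of
$\hPi\conn(\Qbar_\ell)$.
Thus $[r_\ell(F)]=c(F)$ for $F\in\PiFr$.
This point is rational, because
$[P]=\bigl(\prod_i[G_i']\bigr)\times_{\prod_i\Gamma_i}\Pi$ and each $G_i'$ is admissible.
This proves (a).

For each $i$, the image of $r_\ell(\Pi)$ in $G_i'(\Q_\ell)$ lies in $G_i'(\Z_\ell)$ for
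almost all $\ell$.
Hence we have a continuous map $\Pi\longrightarrow G_i'(\Ap)$, and (b) follows.
Finally, each $G_i'(\R)$ is compact and maps onto $\Gamma_i$, which gives the assertion
about $P(\R)$.
\end{proof}

To handle groups that are reductive but not semisimple, we enlarge $P$ by a variant of
the construction in \cite[\S\S3 and 6]{drinfeld}.
Let $\deg\colon\Pi\longrightarrow\Gal(\overline\F_p/\F_p)=\widehat\Z$ be the natural map,
normalized so that a Frobenius element at a closed point has the degree of that point over
$\F_p$.
Its kernel is $\Pi\geo$.

Let $\sU\subset\Qbar^\times$ be the group of algebraic numbers that are units at all finite
places not above $p$.
Let $D$ be the $\Q$-group scheme of multiplicative type whose character group is the Galois
module $\sU$.
The inclusion of $\sU$ in $\Qbar^\times$ is a point $d\in D(\Q)$.
The torsion subgroup of $\sU$ consists of all roots of unity.
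So $D/D\conn$ is the constant group $\widehat\Z$, and $d$ maps to $1$ in it.
Each algebraic quotient of $D$ is a closed subgroup of a product of groups
$\Res_{K/\Q}\mathbb G_m$, in which the coordinates of $d$ are units away from $p$.
Therefore $m\mapsto d^m$ extends to a continuous homomorphism
$\widehat\Z\longrightarrow D(\Ap)$.
Define
\[
P^+=P\times_{\widehat\Z}D,
\qquad
r_\ell^+(x)=\bigl(r_\ell(x),d^{\deg x}\bigr)\in P^+(\Q_\ell)
\quad(x\in\Pi).
\]
Statements (a) and (b) of Theorem \ref{thm:completion} remain true for $P^+$ and $r_\ell^+$.
Let $P\geo$ be the kernel of $P^+\longrightarrow D$.
Its identity component is $P\conn$.

\begin{lem}
\label{lem:reductive}
The Zariski closures of $r_\ell^+(\Pi\geo)$ and $r_\ell^+(\Pi)$ are $P\geo_{\Q_\ell}$ and
$P^+_{\Q_\ell}$.
If $(\rho_\lambda)$ is an $E$-compatible system and $\lambda\mid\ell$, then
$\rho_\lambda=R_\lambda\circ r_\ell^+$ for a unique $E_\lambda$-homomorphism
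$R_\lambda\colon P^+_{E_\lambda}\longrightarrow\GL_n$.
\end{lem}

\begin{proof}
The closure of $r_\ell(\Pi\geo)$ is a normal subgroup of $P_{\Q_\ell}$ with commutative
quotient, so it contains the identity component.
Its image in $\Pi$ is $\Pi\geo$.
This gives the first closure.
Write $\deg(\Pi)=f\widehat\Z$, with $f$ a positive integer.
The characters of $D$ that kill $d^f$ are the $f$th roots of unity.
So the closure of the group generated by $d^f$ is the preimage of $f\widehat\Z$ in $D$,
which is the image of $P^+$.
This gives the second closure.

Let $\tau$ be an irreducible constituent of $\rho_\lambda\otimes\Qbar_\ell$.
By \cite[1.3.4]{deligne:weil2}, there is a unit $u\in\Qbar_\ell$ such that
$\tau\otimes u^{-\deg}$ has determinant of finite order.
This twist is then a representation of $\hPi_\ell$ \cite[\S1.7.1]{drinfeld}.
The Frobenius eigenvalues of a compatible system are algebraic, and are units at every
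finite place not above $p$.
Evaluating $\det\tau$ at a Frobenius element, we see that the same is true of $u$.
So $u^{\deg}$ comes from a character of $D$.
Hence $R_\lambda$ exists over $\Qbar_\ell$.
By density, it is unique and defined over $E_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:common-form}]
By Lemma \ref{lem:reductive}, the images of $P^+_{E_\lambda}$ and $P\geo_{E_\lambda}$ under
$R_\lambda$ are $G_\lambda$ and $G_\lambda\geo$.

Choose one place $\lambda_0$, and an $E$-embedding of $\Qbar$ in $\overline E_{\lambda_0}$.
Since $P^+$ is pro-reductive, $R_{\lambda_0}$ is isomorphic over $\overline E_{\lambda_0}$ to
a representation $R$ defined over $\Qbar$.
Let $\chi$ be the character of $R$.
The points $[r_\ell^+(F)]$, for $F\in\PiFr$, form a dense set of rational points of $[P^+]$
that does not depend on $\ell$.
The value of $\chi$ at $[r_\ell^+(F)]$ is $\tr\rho_{\lambda_0}(F)$, which lies in $E$ and
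equals $\tr\rho_\lambda(F)$ for every $\lambda$.
Hence $\chi$ is defined over $E$, and it is the character of every $R_\lambda$.

It follows that the isomorphism class of $R$ is fixed by $\Gal(E)$, so the kernel $N$ of $R$
is defined over $E$.
It also follows that $\ker R_\lambda=N_{E_\lambda}$.
Put $G=P^+_E/N$.
Then $R_\lambda$ induces an isomorphism $G_{E_\lambda}\longrightarrow G_\lambda$, and we let
$\varphi_\lambda$ be its inverse.

The map $r_\lambda$ is the composite of $r_\ell^+$ with the projection to $G$, so (a) and (b)
follow from the corresponding properties of $P^+$.
For (c), let $G\geo$ be the image of $P\geo_E$.
For (d), note that $R$ is a representation of the algebraic group $G_{\Qbar}$, and so is
defined over a finite extension $E'$ of $E$.
Over $E'_{\lambda'}$, it has the same character as $R_\lambda$, so the two are isomorphic.
\end{proof}

\begin{rem}
If $X$ is only assumed to be normal, then the fundamental group of its smooth locus maps onto
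$\Pi$.
So the groups $G_\lambda$ have a common $E$-form in that case as well.
\end{rem}

Before proving Theorem \ref{thm:representations}, we recall a criterion of Tits
\cite[Th\'eor\`emes 3.3 and 7.2]{tits}.
Let $M$ be a connected reductive group over a field $k$ of characteristic zero.
Each irreducible representation $\mu$ of $M_{\kbar}$ has a \emph{Tits algebra}, a class in
the Brauer group of the field $k(\mu)$ over which the character of $\mu$ is defined.
These classes are compatible with extension of $k$, and they are trivial if $M$ is quasisplit.
A representation of $M_{\kbar}$ whose character is defined over $k$ can be realized over $k$
if and only if the multiplicity of each $\mu$ is divisible by the index of its Tits algebra.

\begin{proof}[Proof of Theorem \ref{thm:representations}\textup{(a)}]
Keep the notation of the last proof.
The surjection from $P_E\conn$ to the adjoint group of $G\conn$ factors through $M_E$, where
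$M$ is the product of the adjoint groups of finitely many of the $(G_i')\conn$.
Since $M(\R)$ is compact, complex conjugation acts by $-1$ on $\pi_1(M)$.
So the norm map of Remark \ref{rem:kottwitz} is zero, and $\kappa_\infty$ is surjective.
By that remark, there is a class $\xi\in H^1(\Q,M)$ that is trivial at every $\ell$, and
that twists $M_{\Q_p}$ into its quasisplit inner form.

Let $G^\flat$ be the inner twist of $G\conn$ by the image of $\xi$.
We may regard $R$ as a faithful representation of $G^\flat_{\Qbar}$, and its character is
still defined over $E$.
We claim that it can be realized over every completion of $E$.
At a place $\lambda$ not above $p$, the twist is trivial, and $R_\lambda$ gives a realization.
At places above $p$, the group $G^\flat$ is quasisplit.
The remaining completions are isomorphic to $\C$.

The index of a Brauer class over a number field is the least common multiple of its local
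indices.
By the criterion of Tits, $R$ can therefore be realized over $E$.
The image of $G^\flat$ in $\GL_n$ is the required common form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:representations}\textup{(b)}]
Let $\zeta$ be a primitive fifth root of unity, let $K=\Q(\sqrt5)$, and let $\theta$ be the
nontrivial automorphism of $K$.
Let $\mathfrak q$ be the unique place of $K$ above $5$.
For a quaternion algebra $B$ over $K$, put $S(B)=\Res_{K/\Q}\SL_1(B)$.

We start from the family of smooth projective curves of genus $4$ given by
\[
y^5=x(x-1)(x-t),\qquad t\in\mathbb P^1\smallsetminus\{0,1,\infty\},
\]
whose Jacobians were studied by Shimura \cite{shimura}.
The integral $H^1$ of a complex fiber is a $\Z[\zeta]$-module of rank $2$.
The different of $\Q(\zeta)$ has the totally imaginary generator $(\zeta-\zeta\inv)^3$, so
the intersection pairing comes from a unimodular hermitian form $h$ on this module.
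By the Chevalley--Weil formula, the eigenspaces of $\zeta$ on the holomorphic differentials
have dimensions $0,1,1,2$.
Thus $h$ is definite at exactly one of the two real places of $K$.
Write $\SU(h)=\SL_1(B)$.
Then $B$ is ramified at exactly one real place.
It is split at each finite place other than $\mathfrak q$, since $h$ is unimodular and
$\Q(\zeta)/K$ is unramified there.
Hence $B$ is ramified at $\mathfrak q$.

Let $S$ be the identity component of the Zariski closure, over $\Q$, of the topological
monodromy group of the family.
It is semisimple \cite[4.2.9]{deligne:hodge2}, so it lies in $S(B)$.
If it were trivial, then the variation of Hodge structure would be constant on a finite
cover, and all fibers would be isomorphic by Torelli's theorem.
This is impossible, because a fiber has finitely many automorphisms of order $5$, and so
determines $t$ up to finitely many choices.
Now $\Gal(\Q)$ interchanges the two factors of $S(B)_{\Qbar}=\SL_2\times\SL_2$.
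So if $S\neq S(B)$, then $S$ has type $A_1$, and the projection
$S_K\longrightarrow\SL_1(B)$ is an isomorphism.
But then $B$ would be defined over $\Q$, and would behave in the same way at the two real
places.
Therefore $S=S(B)$.

The family is smooth and proper over $\mathbb P^1_{\Z_p}\smallsetminus\{0,1,\infty\}$.
By the specialization theorem for tame fundamental groups \cite[Expos\'e XIII, \S2]{sga1},
its $\ell$-adic $H^1$ has the same geometric monodromy group in characteristic $p$ as in
characteristic zero.
After semisimplifying, we thus have a $\Q$-compatible system on
$X=\mathbb P^1_{\F_p}\smallsetminus\{0,1,\infty\}$ with
$(G_\ell\geo)\conn\cong S(B)_{\Q_\ell}$ for every $\ell$.

Say that a quaternion algebra over $K$ is \emph{similar to $B$ away from $p$} if, among the
finite places not above $p$, it is ramified exactly at $\mathfrak q$.
A $\Q$-group that is isomorphic to $S(B)$ over every $\Q_\ell$ is simply connected of type
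$A_1\times A_1$, and its factors are defined over $K$ by Chebotarev's theorem.
So it has the form $S(B')$, with $B'$ similar to $B$ away from $p$.

This applies to the group $(G\geo)\conn$ of Theorem \ref{thm:common-form}, which by
construction is a quotient of $P\conn$.
We thus have a surjection $P\conn\longrightarrow S(B')$ over $\Q$.
Since $P\conn$ is the inverse limit of the groups $P\times_\Pi U$, for $U$ open in $\Pi$, and
$S(B')$ is of finite type, the surjection extends to one of these groups.
Composing with $r_\ell$, we obtain homomorphisms
\[
\psi_\ell\colon U\longrightarrow S(B')(\Q_\ell)
\]
with Zariski-dense image, whose Frobenius classes are rational and independent of $\ell$.

Let $W$ be the standard representation of $\SL_2$, and consider the representation
\[
V=(W\boxtimes\Sym^3W)\oplus(\Sym^3W\boxtimes W)
\]
of $\SL_2\times\SL_2$.
It has dimension $16$, and its isomorphism class is fixed by all automorphisms of
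$\SL_2\times\SL_2$.
View it as a representation of $S(B'')_{\Qbar}$, where $B''$ is any quaternion algebra over
$K$.
Its character is defined over $\Q$, and each summand has Tits algebra
$B''\otimes_K{}^\theta B''$.
By the criterion of Tits, $V$ can be realized over a field $k$ if and only if
\begin{equation}
\label{eq:tits}
\text{$B''\otimes_K{}^\theta B''$ is split by $K\otimes_\Q k$.}
\end{equation}

Condition \eqref{eq:tits} holds for $B''=B'$ and $k=\Q_\ell$.
Indeed, $B'$ and ${}^\theta B'$ are both ramified at $\mathfrak q$, and both split at the other
finite places not above $p$.
Composing $\psi_\ell$ with a realization of $V$ over $\Q_\ell$, we obtain a $\Q$-compatible
system of rank $16$ on the curve $X_U$.
Its monodromy groups are connected and semisimple, with simply connected covers
$S(B')_{\Q_\ell}$.
It is pure of weight $0$ by Lemma \ref{lem:traces}.

Suppose that the inclusions of these groups in $\GL_{16}$ had a common $\Q$-form.
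Its simply connected cover would be $S(B'')$, for some $B''$ similar to $B$ away from $p$, and
$V$ would be realizable over $\Q$ for this group.
By \eqref{eq:tits}, the set of places at which $B''$ ramifies would be stable under $\theta$.
But $\theta$ interchanges the two real places of $K$, and, since $p\equiv1\pmod5$, it also
interchanges the two places above $p$.
The only other ramified place is $\mathfrak q$.
So $B''$ would be ramified at an odd number of places, which is impossible.
\end{proof}

\section{Remarks on Uniqueness and the Place $p$}
\label{sec:remarks}

In this section, we describe the freedom in our construction in cohomological terms.
Let $G'$ be one of the groups $G_i'$, and use the notation of \S\ref{sec:forms}.
Let $H'$ be the resulting $\Q$-form of $H$.

By Remark \ref{rem:h1}, the admissible $\Q$-forms with the same localizations as $G'$ at all
$v\neq p$ are classified, up to equivalence, by the kernel of
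$H^1(\Q,H')\longrightarrow\prod_{v\neq p}H^1(\Q_v,H')$.
The coboundary map identifies $H^1(\Q_v,H')$ with $H^2(\Q_v,Z^\Gamma)$ for finite $v$.
It also identifies $H^1(\Q,H')$ with the fiber product of $H^2(\Q,Z^\Gamma)$ and $H^1(\R,H')$
over $H^2(\R,Z^\Gamma)$ \cite[\S5]{borovoi:memoir}.
Our choices are therefore parametrized by the finite group
\[
\ker\Bigl[H^2(\Q,Z^\Gamma)\longrightarrow\prod_{v\neq p}H^2(\Q_v,Z^\Gamma)\Bigr].
\]
In particular, $G'$ is unique up to equivalence when $Z^\Gamma$ is trivial.

Suppose that we are also given an admissible $\Q_p$-form, with class
$\xi_p\in H^1(\Q_p,H')$.
As in the proof of Theorem \ref{thm:representations}(a), the map $\kappa_\infty$ for $H'$ is
surjective.
So there is an admissible $\Q$-form with the prescribed localization at every prime, including
$p$, although it may not be compact over $\R$.
One can also keep the real form $G_\infty$ exactly when the image of $\kappa_p(\xi_p)$ in
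$\pi_1(H')_{\Gal(\Q)}$ vanishes.
This last group is killed by $2$, since complex conjugation acts by $-1$.

For a form at $p$ arising from overconvergent $F$-isocrystals, this vanishing is a reciprocity
law of the kind conjectured in \cite[Appendix E]{drinfeld}.
We do not prove those conjectures, and none of our results depends on them.

\begin{thebibliography}{99}

\bibitem{adler-lansky}
J.~D. Adler and J.~M. Lansky,
\emph{Root data with group actions},
arXiv preprint, July 2017.

\bibitem{bgp}
G.~B\"ockle, W.~Gajda, and S.~Petersen,
\emph{On the semisimplicity of reductions and adelic openness for $E$-rational compatible
systems over global function fields},
Trans. Amer. Math. Soc. \textbf{372} (2019); arXiv:1901.03654.

\bibitem{borovoi:h2}
M.~Borovoi,
\emph{Abelianization of the second nonabelian Galois cohomology},
Duke Math. J. \textbf{72} (1993), 217--239.

\bibitem{borovoi:memoir}
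M.~Borovoi,
\emph{Abelian Galois cohomology of reductive groups},
Mem. Amer. Math. Soc. \textbf{132} (1998), no.~626.

\bibitem{chin}
C.~Chin,
\emph{Independence of $\ell$ of monodromy groups},
J. Amer. Math. Soc. \textbf{17} (2004), 723--747.

\bibitem{deligne:hodge2}
P.~Deligne,
\emph{Th\'eorie de Hodge, II},
Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{deligne:weil2}
P.~Deligne,
\emph{La conjecture de Weil, II},
Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{deligne:finitude}
P.~Deligne,
\emph{Finitude de l'extension de $\Q$ engendr\'ee par des traces de Frobenius, en
caract\'eristique finie},
Mosc. Math. J. \textbf{12} (2012), 497--514.

\bibitem{drinfeld}
V.~Drinfeld,
\emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a
finite field},
Adv. Math. \textbf{327} (2018), 708--788; arXiv:1509.06059.

\bibitem{glr}
D.~Gaitsgory, K.~Lin, and W.~Reeves,
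\emph{On the excursion algebra},
arXiv:2602.11343.

\bibitem{sga1}
A.~Grothendieck et al.,
\emph{Rev\^etements \'etales et groupe fondamental (SGA 1)},
Lecture Notes in Math., vol.~224, Springer, 1971.

\bibitem{hui}
C.~Y. Hui,
\emph{On the rationality of algebraic monodromy groups of compatible systems},
J. Eur. Math. Soc. (2025); arXiv:1805.08383.

\bibitem{kottwitz}
R.~E. Kottwitz,
\emph{Stable trace formula: elliptic singular terms},
Math. Ann. \textbf{275} (1986), 365--399.

\bibitem{lafforgue}
L.~Lafforgue,
\emph{Chtoucas de Drinfeld et correspondance de Langlands},
Invent. Math. \textbf{147} (2002), 1--241.

\bibitem{larsen-pink}
M.~Larsen and R.~Pink,
\emph{Abelian varieties, $\ell$-adic representations, and $\ell$-independence},
Math. Ann. \textbf{302} (1995), 561--579.

\bibitem{milne}
J.~S. Milne,
\emph{Arithmetic duality theorems},
2nd ed., BookSurge, 2006.

\bibitem{platonov-rapinchuk}
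V.~Platonov and A.~Rapinchuk,
\emph{Algebraic groups and number theory},
Academic Press, 1994.

\bibitem{shimura}
G.~Shimura,
\emph{On purely transcendental fields of automorphic functions of several variables},
Osaka J. Math. \textbf{1} (1964), 1--14.

\bibitem{tits}
J.~Tits,
\emph{Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps
quelconque},
J. Reine Angew. Math. \textbf{247} (1971), 196--220.

\end{thebibliography}

\end{document}
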